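\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}
\newcommand{\lcm}{\operatorname{lcm}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A rate of M\"obius disjointness]{A rate of M\"obius disjointness for homogeneous dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected Lie group, $\Gamma\subset G$ a discrete subgroup, and $T$ a quasi-unipotent affine map of $\Gamma\backslash G$. We prove that $\sum_{n\le N}\mu(n)f(T^nx)\ll N(\log N)^{-1+\epsilon}$ for every compactly supported H\"older function $f$, uniformly in $x$. The same bound holds for every sequence of polynomial complexity. The proof uses no form of Ratner's theorems. Its arithmetic input is the recently established zero-free half-plane for Dirichlet $L$-functions.
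\end{abstract}

\maketitle

\section{Introduction}

The M\"obius function $\mu(n)$ equals $(-1)^r$ on products of $r$ distinct primes and vanishes elsewhere. Its signs are expected to be unrelated to any simply generated sequence. The model result is Davenport's estimate \cite{Da}
\[
\sup_{\alpha\in\R}\Big|\sum_{n\le N}\mu(n)\ex(\alpha n)\Big|\ll_A\frac{N}{(\log N)^A},\qquad \ex(t)=\exp(2\pi it).
\]
Sarnak \cite{S} conjectured that $\sum_{n\le N}\mu(n)f(T^nx)=o(N)$ for every point $x$ and every continuous function $f$ in a compact system of zero entropy.

Homogeneous dynamics supplied some of the first cases. Green and Tao \cite{GT} extended Davenport's estimate to nilmanifolds, and Bourgain, Sarnak and Ziegler \cite{BSZ} obtained $o(N)$ for horocycle maps. Peckner \cite{P} then obtained $o(N)$ for every Ad-unipotent translation on a finite volume quotient $\Gamma\backslash G$. The last two proofs depend on Ratner's theorems and give no rate. Peckner pointed to two further problems: to find a rate, and to treat quasi-unipotent affine maps.

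Later general criteria, such as those of Frantzikinakis--Host \cite{FH} for logarithmic averages and Huang--Wang--Ye \cite{HWY} for subpolynomial measure complexity, are also qualitative. For horocycle maps on certain arithmetic quotients of $SL_2(\R)$, Forni, Kanigowski and Radziwi\l\l\ \cite{FKR} derive bilinear estimates from the effective equidistribution theorem of \cite{LMW}, and record a criterion that turns such estimates into a saving of $(\log\log N)^{-4}$. We know of no rate in the literature in the generality of \cite{P}.

In this paper we address both problems. Let $G$ be a connected real Lie group and $\Gamma$ a discrete subgroup. Give $\Gamma\backslash G$ the metric induced by a left-invariant Riemannian metric on $G$. An \emph{affine map} has the form $T(\Gamma x)=\Gamma\alpha(x)g$, where $g\in G$ and $\alpha$ is an automorphism with $\alpha(\Gamma)=\Gamma$. It is \emph{quasi-unipotent} if every eigenvalue of its derivative $\mathrm{Ad}(g^{-1})\circ\mathrm{d}\alpha$ has modulus one.

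\begin{thm}\label{thm:main}
Let $T$ be a quasi-unipotent affine map of $\Gamma\backslash G$, and let $f$ be a compactly supported H\"older function. For every $\epsilon>0$ and $N\ge2$,
\[
\sup_{x\in\Gamma\backslash G}\Big|\sum_{n\le N}\mu(n)f(T^nx)\Big|\ll_{T,f,\epsilon}\frac{N}{(\log N)^{1-\epsilon}}.
\]
More generally, if $\theta>0$ and $H\in[N^\theta,N]$ is an integer, then
\[
\sum_{0\le k<N/H}\ \sup_{x\in\Gamma\backslash G}\Big|\sum_{kH<n\le (k+1)H}\mu(n)f(T^nx)\Big|\ll_{T,f,\epsilon,\theta}\frac{N}{(\log N)^{1-\epsilon}}.
\]
\end{thm}

Peckner's theorem follows by approximation, since a unipotent orbit in a finite volume quotient loses no mass at infinity \cite{R}. The only property of $T$ that we use is that nearby orbits separate at most polynomially fast.

\begin{defi}\label{def:complexity}
A sequence $F:\Z\to\mathbb{C}$ with $|F|\le1$ has \emph{complexity exponent $C$} if, for every integer $L\ge2$, there is a partition of $\Z$ into at most $L^C$ classes, called \emph{$L$-types}, such that $|F(n+h)-F(n'+h)|\le 1/L$ whenever $n,n'$ have the same type and $|h|\le L$.
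\end{defi}

\begin{thm}\label{thm:complexity}
If $F$ has complexity exponent $C$, then for every $\epsilon>0$ and $N\ge2$,
\[
\sum_{n\le N}\mu(n)F(n)\ll_{C,\epsilon}\frac{N}{(\log N)^{1-\epsilon}}.
\]
\end{thm}

One expects to save every power of $\log N$, as on nilmanifolds, and we do not prove this. The exponent $1$ is the limit of any argument which, like ours, uses only $|\mu(p)|\le1$ at large primes. Indeed, changing the signs at the primes in $(N/2,N]$ can move the sum by $\gg N/\log N$; compare \cite{MV}. To go further one would have to take account of the orbit at prime times.

\subsection{Necessary background}
We quote one deep result, from a recent preprint.

\begin{thm}[\cite{O}]\label{thm:zerofree}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{thm}

By Perron's formula it follows that, for $\chi$ modulo $q$, $\tau\in\R$ and $x\ge2$,
\begin{equation}\label{eq:pnt}
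\sum_{p\le x}\chi(p)p^{i\tau}\log p=1_{\chi\text{ principal}}\,\frac{x^{1+i\tau}}{1+i\tau}+O\big(x^{9/10}\log^2(q(|\tau|+2))\big).
\end{equation}
This is used only in Lemma \ref{lem:decomp}, where any fixed zero-free half-plane would serve. Sections \ref{sec:windows} and \ref{sec:dilations} do not depend on it.

We let $N\to\infty$ along a sequence, and allow all objects not declared fixed to depend on $N$. Statements proved along every such sequence hold uniformly. We write $A\les B$ for $|A|\le N^{o(1)}B$, uniformly in all running variables, and $A\approx B$ for $A\les B\les A$. \emph{Bounded} means $\les1$, and \emph{many} means a proportion $\ges1$. All lengths are $N^{O(1)}$, so the divisor function is bounded. A function on $\Z$ is \emph{at scale $X$} if it is bounded and supported on positive integers $n\approx X$.

Put $V_df(n)=f(dn)$ and $V[a]=\sum_da(d)V_d$. We call $a$ a \emph{weight of size $D$} if $Da$ is at scale $D$. For such a weight we write $V=V[a]$ and
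\[
V^*v(n)=D\sum_{d\mid n}\overline{a(d)}\,v(n/d),\qquad\text{so that}\qquad
\sum_n V^*v(n)\overline{f(n)}=D\sum_n v(n)\overline{Vf(n)}.
\]
Thus $V$ divides scales by $D$, and $V^*$ multiplies them by $D$.

Let $\cC$ denote complex conjugation. For $h\in\Z^k$ and real $H\ge1$ put
\[
\Delta_hu(n)=\prod_{\omega\in\{0,1\}^k}\cC^{|\omega|}u(n+\omega\cdot h),\qquad
\phi_H(h)=\prod_{i=1}^k\frac1H\Big(1-\frac{|h_i|}H\Big)_+ .
\]
The function $H^k\phi_H$ is an average of additive characters. For $u$ bounded and supported in an interval of length $\les X$, we use the Gowers norm and its local version
\[
\|u\|_{U^k}^{2^k}=\sum_{n,h}\Delta_hu(n),\qquad
U_{k,H}(u)=\frac1X\sum_{n,h}\phi_H(h)\Delta_hu(n).
\]

We describe structured functions by a norm from communication complexity; compare \cite{BNS}. Let $t_1,\dots,t_k$ range over finite sets, with $k\ge2$. A \emph{cylinder product} is a function $\prod_ib_i(t_1,\dots,t_k)$ in which $|b_i|\le1$ and $b_i$ does not depend on $t_i$. The \emph{cylinder norm} has the convex hull of these as its unit ball. It is submultiplicative and dominates the supremum norm. If we freeze a given set of at most $k-2$ variables and every resulting slice has norm at most $1$, then so does the whole function. To see this, write each slice as the expectation of a random cylinder product.

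A function $\Phi$ on $\Z^\rho$ is \emph{$(k,H)$-dual} if the cylinder norm of $\Phi(x+t_1+\dots+t_k)$, for $\|t_i\|_\infty\le H$, is bounded uniformly in $x$.

\begin{lem}\label{lem:gowers}
Let $u$ be as above, $k\ge2$ and $1\le H\le X$.
\begin{enumerate}
\item[(i)] We have $0\le XH^kU_{k,H}(u)\le\|u\|_{U^k}^{2^k}$. The first inequality also holds for $k=1$.
\item[(ii)] If $|\sum u\overline\Phi|\ges X$ for a $(k,H)$-dual $\Phi$, then $U_{k,H'}(u)\ges1$ for $1\le H'\le H$.
\item[(iii)] If $U_{k,H}(u)\ges1$, then $|\sum u\overline\Phi|\ges X$ for a $(k,H)$-dual $\Phi$ supported within distance $H$ of the support of $u$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $t_i$ range over the integers in $[\sigma_i,\sigma_i+H')$, with independent $\sigma_i$ uniform in $(-1,0]$. Then $XH'^{2k}U_{k,H'}(u)$ is the expectation of the sum over $n$ of the $2^k$-th power of the unnormalized box norm of $u(n+t_1+\dots+t_k)$. This gives nonnegativity. It also gives (ii), since the box norm controls correlation with cylinder products. The upper bound in (i) follows from the Gowers--Cauchy--Schwarz inequality on expanding $H^k\phi_H$ in characters. For (iii), take
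\[
\overline{\Phi(n)}=\sum_h\phi_H(h)\prod_{\omega\ne0}\cC^{|\omega|}u(n+\omega\cdot h).
\]
After replacing $n$ by $n+\sum t_i$ and $h_i$ by $h_i-t_i$, every factor omits some $t_i$.
\end{proof}

Our proof has three stages. In Section \ref{sec:windows} we show that if $V^*v$ has a large Gowers norm on long windows, then $a$ correlates with $d^{i\tau}$ on a progression. This is a degree lowering argument in the spirit of Peluse--Prendiville \cite{PP}, and it needs no inverse theorem. In Section \ref{sec:dilations} we deduce a power saving for $VF$ when $D$ is a small power of $N$. The passage from low complexity to Gowers norms descends from Tao's entropy decrement argument \cite{Ta} and the treatment of sign patterns in \cite{MRTTZ}. The idea of lengthening the windows by moving to larger scales comes from work on Fourier uniformity, in particular that of Walsh; see \cite{MRT,W}. In Section \ref{sec:general} we use the power saving to gain a constant factor from each of $\asymp\log\log N$ ranges of primes, and we multiply these gains.

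\section{The case of long windows}\label{sec:windows}

Throughout this section $a$ is a weight of size $D=N^{\gamma+o(1)}$, with $\gamma>0$ fixed. The function $v$ is at scale $X/D$, and $u=V^*v$. Our goal is the following.

\begin{thm}\label{thm:windows}
Fix $k\ge2$ and $A>0$. There is $K=K(k,A,\gamma)$ such that, if $N^K\le H\le X\le N^AH$ and $U_{k,H}(u)\ges1$, then
\[
\Big|\sum_{d\equiv r\ (\mathrm{mod}\ q)}a(d)d^{i\tau}\Big|\ges1
\]
for some $q\les1$, some $r$, and some $|\tau|\le N^{O(1)}$.
\end{thm}

It will follow by iterating the next statement.

\begin{prop}\label{prop:lower}
Fix $s\ge1$ and $A>0$. There are $K,A'$, depending only on $s,A,\gamma$, with the following property. If $N^K\le H\le X\le N^AH$ and $U_{s+1,H}(u)\ges1$, then for $H'=HN^{-A'}$ and some $q\les1$,
\begin{equation}\label{eq:lower}
\sum_{h\in\Z^s}\phi_{H'}(h)1_{q\mid h_s}\sum_n\Delta_hu(n)\ges X.
\end{equation}
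\end{prop}

\subsection{Dual functions on sublattices}
We first show that the mean of a dual function on a typical sublattice is governed by its means on sublattices of small index.

\begin{lem}\label{lem:restrict}
For $k\ge2$ and $\rho\ge1$ there are $K_0,c>0$ such that the following holds. Let $e$ be uniform on an interval of integers $\cM\subset[1,E]$, and put $L=\lceil E^{K_0}\rceil$. Let $\Psi$ be $(k,L)$-dual on $\Z^\rho$, and suppose that $\les S$ points lie within distance $kL$ of its support. Put $\mathcal A(g)=S^{-1}g^\rho\sum_x\Psi(gx)$. Then, for $1\le P\le|\cM|$,
\[
\E_e\Big|\mathcal A(e)-\sum_{g\mid e,\ g\le P}\lambda_{e,g}\mathcal A(g)\Big|\les P^{-c},
\]
where the $\lambda_{e,g}$ are bounded and do not depend on $\Psi$.

In particular, if $|\cM|$ exceeds a fixed power of $N$ and $\E_e|\mathcal A(e)|\ges1$, then $|\mathcal A(g)|\ges1$ for some $g\les1$. This also holds for linear combinations of such functions $\mathcal A$ whose coefficients have bounded $\ell^1$ norm.
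\end{lem}

\begin{proof}
The function $\nu_g(x)=g^\rho1_{x\in g\Z^\rho}$ is the sum of the characters of order dividing $g$. Let $\vartheta_e$ be the sum of the characters whose order divides $e$ and exceeds $P$. M\"obius inversion gives $\vartheta_e=\nu_e-\sum_{g\mid e,\,g\le P}\lambda_{e,g}\nu_g$ with bounded coefficients. Hence $|\vartheta_e|\les\sum_{g\mid e}\nu_g$.

Shift $x$ by $t_1+\dots+t_k$, with $t_i$ uniform in $[1,L]^\rho$. It then suffices to bound
\[
\E_e\E_t\,\xi(e)\,\vartheta_e(x+t_1+\dots+t_k)\prod_ib_i(t)
\]
for $|\xi|\le1$ and any cylinder product. For $0\le i\le k$, take independent copies $(e_\omega)_{\omega\in\{0,1\}^i}$ of $e$, duplicate $t_1,\dots,t_i$, and put
\[
\Theta_i=\prod_\omega\vartheta_{e_\omega}\Big(x+\sum_{l\le i}t_l^{\omega_l}+\sum_{l>i}t_l\Big),\qquad
S_i=\sup\Big|\E\,\xi\,\Theta_i\prod_{l>i}B_l\Big|.
\]
Here $|B_l|\le1$, and $B_l$ depends on neither $t_l$ nor the $e_\omega$. The function $\xi$ depends only on the $e_\omega$, satisfies $|\xi|\le1$, and vanishes unless their pairwise greatest common divisors are at most $P_i$. We choose $1=P_0\le\dots\le P_k=P^{2^{-k}}$ below.

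For $i<k$ we have $\E_{t_{i+1}}|\Theta_i|\les P_i^{\rho4^k}$ on the support of $\xi$, by the Chinese remainder theorem. Two independent copies of $e$ have a common divisor exceeding $P_{i+1}$ with probability $\les1/P_{i+1}$. Apply Cauchy--Schwarz to remove $B_{i+1}$, duplicating $t_{i+1}$ and all the $e_\omega$. Separating the tuples with a large common divisor gives
\[
S_i^2\le S_{i+1}+N^{o(1)}P_i^{K'}/P_{i+1},\qquad K'=2\rho4^k.
\]
In $S_k$, average over $t_k^0$ first. A product of characters of orders $f_\omega\mid e_\omega$ can be trivial only if $f_0\le\prod_{\omega\neq0}\gcd(e_0,e_\omega)\le P$, and this is excluded. So the mean over a full period vanishes, and $S_k\les1/E$ if $K_0$ is large. Taking $P_{i+1}=P_i^{K'+1}$ for $i\ge1$ gives $S_0\les P^{-c}$. For the last assertions, take $P=N^{o(1)}$ sufficiently large.
\end{proof}

\subsection{Positive functions}
Call a finitely supported function on $\Z^s$ \emph{positive} if its Fourier transform in any one variable, with the others frozen, is nonnegative. This class is closed under products, conjugation and $f\mapsto f(d\,\cdot)$. It is also closed under the operations
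\[
f^{(d)}(h)=d^sf(h/d)1_{h\in d\Z^s},\qquad
(f*_if')(h)=\frac1H\sum_tf(\dots,h_i-t,\dots)f'(\dots,t,\dots).
\]
Write $[f,f']=\sum_hf(h)\overline{f'(h)}$. This is nonnegative for positive $f,f'$. Expanding in characters, one variable at a time, shows that a positive $f$ satisfies
\begin{equation}\label{eq:sublattice}
\sum_hf(h)\le g^s\sum_hf(gh)\qquad(g\ge1).
\end{equation}

\begin{lem}\label{lem:positive}
Let $c$ be positive, bounded and supported on $|h|\les H$. Put $c^0=c$, $c^i=c^{i-1}*_ic^{i-1}$ and $w=c^s$. Then $w$ has the same three properties, and:
\begin{enumerate}
\item[(a)] $[f,w]\les[f,c]$ for every positive $f$.
\item[(b)] If $[c,c]\ges H^s$, then $[c,w]\ges H^s$.
\item[(c)] The operator $\mathcal Lf=(\cdots(f*_sc^{s-1})\cdots)*_1c^0$ satisfies $[f,w]=[\mathcal Lf,c]$ and $[\mathcal Lf,\mathcal Lf']\les[f,f']$ for positive $f,f'$. If $d\le H$ and $f$ is bounded and supported on $|h|\les H/d$, then $\mathcal Lf^{(d)}$ is bounded and supported on $|h|\les H$.
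\item[(d)] $w$ is $(2^s,H)$-dual.
\end{enumerate}
\end{lem}

\begin{proof}
In the variable $h_i$ we have $0\le\widehat{c^{i-1}}\les H$ and $\widehat{c^i}=(\widehat{c^{i-1}})^2/H$. Plancherel's identity, applied in one variable at a time, gives (a) and the first part of (c). For the second part of (c), each convolution averages out one factor $d1_{d\mid h_i}$. By Cauchy--Schwarz on the Fourier side,
\[
[c,c^{i-1}]^2\le H\,[c,c^i]\sum_{h:\,h_i=0}c(h)\les H^s[c,c^i],
\]
which gives (b).

For (d), we show that $c^i$ is $(2^i,H)$-dual with respect to shifts in the first $i$ coordinates. Divide the $2^i$ shifts into two halves. Translate $t$ in the definition of $c^{i-1}*_ic^{i-1}$ so that the $i$-th argument of the first factor involves only the first half, and that of the second factor only the second half. For $i=1$ we are done. For $i>1$, freeze the first half. The first factor then has bounded cylinder norm in the second half, by induction, and hence in all the shifts. The second factor is symmetric, and $\les H$ values of $t$ contribute.
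\end{proof}

\subsection{Lowering the degree}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Put $Z=X/H$, and partition $(0,\infty)$ into \emph{windows} whose endpoints have ratio $1+1/Z$. There are $\les Z$ windows $I$ meeting the support of $u$, each of length $\approx H$. The functions
\[
c_I(h)=\frac1H\sum_n\Delta_h(u1_I)(n),\qquad h\in\Z^s,
\]
satisfy the hypotheses of Lemma \ref{lem:positive}. Let $w_I$ be the resulting functions, and write $c_x=c_I$ and $w_x=w_I$ for $x\in I$. By Lemma \ref{lem:gowers}(iii), $u1_I$ correlates with an $(s+1,H)$-dual function for many $I$. For these $I$, parts (ii) and (i) of that lemma give $[c_I,c_I]\ges H^s$, and therefore
\begin{equation}\label{eq:cw}
[c_I,w_I]\ges H^s.
\end{equation}

Give triples $(\xi,d,e)\in\R_{>0}\times\mathbb N^2$ the product of $\mathrm d\xi/\xi$ and counting measure. Let $\mathsf R(E)$ be the assertion that
\[
[w_{d\xi}(d\,\cdot),\,w_{e\xi}(e\,\cdot)]\ges(H/E)^s
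\]
on a set of triples of measure $\ges E^2$ with $\xi\approx X/E$ and $d,e\approx E$.

\medskip\noindent\emph{Step 1: $\mathsf R(D)$ holds.}
Consider the weighted Gowers inner product
\[
\langle(f_\omega)\rangle_I=\sum_{n,h}\overline{w_I(h)}\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}f_\omega(n+\omega\cdot h).
\]
As $w_I$ is positive, this is a positive semidefinite form in each pair of opposite faces. The usual proof of the Gowers--Cauchy--Schwarz inequality therefore gives $|\langle(f_\omega)\rangle_I|\le\prod_\omega\langle f_\omega,\dots,f_\omega\rangle_I^{2^{-s}}$.

By \eqref{eq:cw}, the inner product is $\ges H^{s+1}$ when every $f_\omega$ is $u1_I$. Expand $u=V^*v$ at the vertex $\omega=0$. For many $d\approx D$, the inner product has modulus $\ges H^{s+1}/D$ when $f_0(n)=1_{d\mid n}v(n/d)1_I(n)$. Take a finer partition of $(0,\infty)$ into intervals $J$ with endpoint ratio $1+1/(PZ)$. If $P=N^{o(1)}$ is sufficiently large, the intervals containing the endpoints of $I/d$ contribute negligibly. So we may replace $f_0$ by $1_{d\mid n}(v1_J)(n/d)$ for some $J\subset I/d$.

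Split $h$ into the $d^s$ classes $h\equiv r\pmod d$. This amounts to restricting each $f_\omega$ to the class $\omega\cdot r$. Each restricted function has $\langle f_\omega,\dots,f_\omega\rangle_I\les(H/D)^{s+1}$. The inequality above thus gives $\langle f_0,\dots,f_0\rangle_I\ges(H/D)^{s+1}$, that is,
\[
[c'_J,\,w_{d\xi}(d\,\cdot)]\ges(H/D)^s\quad(\xi\in J),\qquad c'_J(h)=\frac DH\sum_m\Delta_h(v1_J)(m).
\]
This holds for many pairs $(J,d)$. The function $c'_J$ does not depend on $d$, and $[c'_J,c'_J]\les(H/D)^s$. Summing over $d$ and applying Cauchy--Schwarz in $h$ proves $\mathsf R(D)$.

\medskip\noindent\emph{Step 2: if $D\le E\le H^{1/3}$, then $\mathsf R(E)$ implies $\mathsf R(E^2)$.}
Put $x=d\xi$ and $f_{d,e}=w_{xe/d}(e\,\cdot)$. For many $x$ there are $\ges E^2$ pairs $(d,e)$ with $[f_{d,e}^{(d)},w_x]\ges H^s$. By Lemma \ref{lem:positive}(c), the bounded functions $\mathcal Lf_{d,e}^{(d)}$ all correlate with $c_x$. By Cauchy--Schwarz, many pairs of them correlate with each other. So for $\ges E^4$ quadruples,
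\[
[f_{d,e}^{(d)},f_{d',e'}^{(d')}]\ges[\mathcal Lf_{d,e}^{(d)},\mathcal Lf_{d',e'}^{(d')}]\ges H^s.
\]
We may keep only quadruples with $\gcd(d,d')\les1$. Then \eqref{eq:sublattice} gives
\[
[w_{xe/d}(ed'\,\cdot),\,w_{xe'/d'}(e'd\,\cdot)]\ges(H/E^2)^s.
\]
This is the required inequality for the triple $(x/(dd'),\,ed',\,e'd)$. By the divisor bound, each triple arises a bounded number of times.

\medskip\noindent\emph{Step 3: frequencies within one window.}
Let $E$ be the first of $D,D^2,D^4,\dots$ that exceeds $NZ$. Then $E\le N^{O_{A,\gamma}(1)}$, so by taking $K$ large we may assume that $H$ exceeds any required fixed power of $E$. Put $M=E/Z\ge N$. In $\mathsf R(E)$, fix $e$ and $e\xi$ by the pigeonhole principle, and put $f=w_{e\xi}(e\,\cdot)$. Group the values of $d$ according to the window containing $d\xi$. For many $I$ we obtain an interval $\cM_I$ of length $\approx M$, containing $\ges M$ integers $d\approx E$ with
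\[
[w_I(d\,\cdot),f]\ges(H/E)^s.
\]

Fix such an $I$ and drop it from the notation. Write $h=(h',l)$ with $l\in\Z$, and take Fourier transforms in $l$. For many pairs $(h',d)$ with $|h'|\les H/E$ we have
\[
\int_0^1\widehat w(dh',\alpha)\widehat f(h',d\alpha)\,\mathrm d\alpha\ges H/E.
\]
Now $\widehat w=(\widehat{c^{s-1}})^2/H$ and $\int_0^1\widehat{c^{s-1}}\les1$. Hence there is $\alpha_d=\alpha_d(h')$ with
\begin{equation}\label{eq:freq}
\widehat w(dh',\alpha_d)\ges H,\qquad\widehat f(h',d\alpha_d)\ges H/E.
\end{equation}
By the large sieve, the points where $\widehat f(h',\cdot)\ges H/E$ lie in a bounded number of arcs of length $E/H$. So for many $h'$ there are $\beta\in\R/\Z$ and a set $\mathcal D\subset\cM_I$ of size $\ges M$ on which \eqref{eq:freq} holds and
\begin{equation}\label{eq:beta}
\|d\alpha_d-\beta\|\le E/H.
\end{equation}
Here $\|\cdot\|$ is the distance to the nearest integer.

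\medskip\noindent\emph{Step 4: the frequencies are nearly rational.}
Fix such an $h'$ and put $r=2^s$. By \eqref{eq:freq},
\[
\sum_{|l|\le H_1}\ \sum_{d\in\mathcal D}w(dh',l)\ex(-\alpha_dl)\ges MH
\]
for a suitable $H_1\approx H$. By Lemma \ref{lem:positive}(d), the function $d\mapsto w(dh',l)$ is $(r,M')$-dual for some $M'\approx M$. Lemma \ref{lem:gowers} now gives
\[
\sum_{|l|\le H_1}\big\|1_{\mathcal D}(d)\,\ex(\alpha_dl)\big\|_{U^r}^{2^r}\ges HM^{r+1}.
\]
Summing the geometric series in $l$, we find $\ges M^{r+1}$ cubes $d_\omega=d+\omega\cdot\mathbf k$ in $\mathcal D$ with
\begin{equation}\label{eq:cube}
\Big\|\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}\alpha_{d_\omega}\Big\|\les\frac1H.
\end{equation}

Consider the homogeneous polynomial
\[
Q(d,\mathbf k)=\sum_\omega(-1)^{|\omega|}\prod_{\omega'\ne\omega}d_{\omega'},
\]
of degree $2^r-1$. It is nonzero, because the rational functions $1/d_\omega$ have distinct poles. It therefore vanishes on only $\les M^r$ of our cubes. Multiplying \eqref{eq:cube} by $\prod d_\omega$ and using \eqref{eq:beta} gives $\|\beta Q\|\le E^{O_s(1)}/H$. Thus $\beta$ lies within $E^{O_s(1)}/H$ of a rational $\beta'$ with reduced denominator $q_0\le E^{O_s(1)}$. Each $\alpha_d$ then lies within $E^{O_s(1)}/H$ of some $\alpha_d'$ with $d\alpha_d'=\beta'$ in $\R/\Z$. Since $H$ is a large power of $E$, \eqref{eq:cube} forces the exact relation
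\begin{equation}\label{eq:exact}
\sum_\omega(-1)^{|\omega|}\alpha'_{d_\omega}=0\quad\text{in }\R/\Z.
\end{equation}
In particular $q_0\mid Q(d,\mathbf k)$ for all our cubes.

Fix an integer vector $\mathbf z$ with $Q(\mathbf z)\ne0$. Our points $(d,\mathbf k)$ have density $\ges1$ in a box of side $\approx M$. By averaging, $2^r$ of them have the form $\mathbf x+t_i\mathbf z$ with distinct $t_i\les1$. Lagrange's formula for the leading coefficient of $Q(\mathbf x+t\mathbf z)$ shows that $q_0$ divides $Q(\mathbf z)\prod_{i<j}(t_i-t_j)$. Hence $q_0\les1$.

By \eqref{eq:exact}, the denominator of $q_0\alpha'_d$ divides both $d$ and $\prod_{\omega\ne0}d_\omega$. It therefore divides $\prod_{\omega\ne0}\gcd(d,\omega\cdot\mathbf k)$. For given $d$, one of these factors exceeds $P$ for a proportion $\les1/P+1/M$ of the $\mathbf k$. Discard those cubes, with $P=N^{o(1)}$ sufficiently large. We conclude that $\alpha'_d$ has bounded denominator for $\ges M$ values of $d$. By the pigeonhole principle there is a single $q\les1$ such that $\|q\alpha_d\|\le E^{O_s(1)}/H$ for many triples $(I,h',d)$.

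\medskip\noindent\emph{Step 5: return to $u$.}
Choose $A'\ge1$ so large that the last bound is at most $1/(NH')$, and put
\[
W_I(h')=\sum_l\phi_{H'}(l)1_{q\mid l}\,w_I(h',l).
\]
The Fourier transform of $\phi_{H'}(l)1_{q\mid l}$ is nonnegative, and it is $\gg1/q$ where $\|q\alpha\|\le1/(10H')$. The derivative of $\widehat w_I$ in $\alpha$ is $\les H^2$, so the first bound in \eqref{eq:freq} persists on an arc of length $\approx1/H$ about $\alpha_d$. Hence $W_I\ge0$ everywhere, and $W_I(dh')\ges1$ for many triples $(I,h',d)$.

If $s\ge2$, then $W_I$ is $(2^s,H)$-dual. Lemma \ref{lem:restrict}, applied with the interval $\cM_I$, and the nonnegativity of $W_I$ give
\[
\sum_{h'}W_I(h')\ges H^{s-1}\qquad\text{for many }I.
\]
For $s=1$ we have this already. The function $W_I$ is also positive. The same argument with arcs, now at frequency zero and in one variable at a time, gives $\sum_{h'}\phi_{H'}(h')W_I(h')\ges1$.

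Thus the positive function $\kappa(h)=\phi_{H'}(h)1_{q\mid h_s}$ satisfies $[\kappa,w_I]\ges1$ for many $I$. By Lemma \ref{lem:positive}(a), $[\kappa,c_I]\ges1$ for these $I$, and $[\kappa,c_I]\ge0$ for all the others. Sum over $I$. Removing the cutoffs $1_I$ costs $\les ZH'\le X/N$, and we obtain \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:windows}]
If $s\ge2$, each value of $h_s$ contributes nonnegatively to $U_{s,H'}(u)$, by Lemma \ref{lem:gowers}(i). So \eqref{eq:lower} implies $U_{s,H'}(u)\ges1$. Apply Proposition \ref{prop:lower} with $s=k-1,\dots,1$. If $K$ is large, we arrive at \eqref{eq:lower} with $s=1$ and some $H'\ge ND$.

It follows that for some class $r_0$ modulo $q$, the function
\[
\psi(x)=\sum_{n\equiv r_0}\phi_{H'}(n-x)u(n)\qquad(x\in\R)
\]
satisfies $|\sum_{n\equiv r_0}u(n)\overline{\psi(n)}|\ges X$. It is bounded, supported on $x\approx X$, and has Lipschitz constant $\les1/H'$. Expand $u=V^*v$ and fix the class $r$ of $d$ modulo $q$. This gives $\sum_m|\sum_{d\equiv r}a(d)\psi(dm)|\ges X/D$. The inner sum has Lipschitz constant $\les1/N$ in $m$, so
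\[
\int_0^\infty\Big|\sum_{d\equiv r}a(d)\psi(dx)\Big|^2\frac{\mathrm dx}x\ges1.
\]
The Mellin transform $\widetilde\psi(\tau)=\int\psi(x)x^{-i\tau-1}\,\mathrm dx$ satisfies $\int|\widetilde\psi|^2\les1$ and $\int\tau^2|\widetilde\psi|^2\les(X/H')^2$. Plancherel's theorem now gives the conclusion with $|\tau|\les X/H'$.
\end{proof}

\section{The case of long dilations}\label{sec:dilations}

Fix $C\ge1$ and $B\ge2$. From now on $F$ has complexity exponent $C$ and is supported in $(N,2N]$. We write $\widehat b(\chi,\tau)=\sum_db(d)\chi(d)d^{i\tau}$.

\begin{defi}
Let $\exp((\log N)^{1/B})\le y\le N^{o(1)}$. A \emph{block} with parameters $(y,Y)$ is a function $b$, supported on integers in $[Y,8Y]\cap(1,y^B]$ with no prime factor $\le y$, such that
\[
\sum_d|b(d)|=1,\qquad|b(d)|\le\frac{(\log N)^B}d,\qquad|\widehat b(\chi,\tau)|\le y^{-1/B}.
\]
The last bound is required whenever $|\tau|$ and the modulus of $\chi$ are at most $\exp((\log N)^2)$.
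\end{defi}

If $e$ has law $|b|$ and $N$ is large, then summing over the primes dividing $Q$ gives
\begin{equation}\label{eq:coprime}
\mathbb P(\gcd(e,Q)>1)\le y^{-1/2}\qquad(1\le Q\le N).
\end{equation}
If $Y^j\le N$, then $j\ll(\log N)^{1-1/B}$, so that $(\log N)^{O(j)}\les1$. An integer in the support of the Dirichlet convolution $|b|^{*j}$ has at most $Bj$ prime factors, and hence at most $j^{Bj}$ ordered factorizations into $j$ parts. Therefore $b^{*j}$ and $|b|^{*j}$ are weights of size $Y^j$. We aim to prove the following power saving.

\begin{thm}\label{thm:dilations}
There is $\gamma_0=\gamma_0(B,C)>0$ with the following property. Let $b$ be a block, and let $D=Y^j=N^{\gamma+o(1)}$ with $\gamma\in(0,\gamma_0]$ fixed. Then for some $c>0$ and all large $N$,
\[
\sum_n|V[b]^jF(n)|^2\le N^{1-c}/D.
\]
\end{thm}

\subsection{From complexity to Gowers norms}
The next lemma says that a function with few types cannot detect divisibility by a typical modulus.

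\begin{lem}\label{lem:types}
Put $\eta=1/(30B)$. Let $y\ge2$, and let $s,\Delta$ be positive integers with $\Delta y^{Bs}\le N^\eta$. Let $\theta=(e_1,\dots,e_s)$ consist of independent positive integers, each at most $y^B$ and satisfying \eqref{eq:coprime}. Let $\nu_\theta,\Psi_\theta$ be functions on $\Z$ such that:
\begin{enumerate}
\item[(i)] $\nu_\theta$ has period $Q_\theta=\Delta e_1\cdots e_s$, and $|\nu_\theta|$ has mean at most $2^s$;
\item[(ii)] if $e_i$ is coprime to $Q_\theta/e_i$, then $\nu_\theta(n)$ is $e_i1_{e_i\mid n}-1$ times a function of period $Q_\theta/e_i$;
\item[(iii)] $|\Psi_\theta|\le1$, and there is a partition of $\Z$ into at most $N^\eta$ classes, independent of $\theta$, such that $|\Psi_\theta(n+t)-\Psi_\theta(n'+t)|\le y^{-s}$ for $n,n'$ in the same class and $1\le t\le\Delta y^{Bs}$.
\end{enumerate}
Then, for every interval $I$ of length at least $N^{1/2}$,
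\[
\E_\theta\big|\E_{n\in I}\,\nu_\theta(n)\Psi_\theta(n)\big|\ll4^sy^{-s/8}.
\]
\end{lem}

\begin{proof}
We remove the absolute value by absorbing a phase into $\Psi_\theta$. Let $\sigma(n)$ be the class of $n$, and choose a representative $n_\sigma$ of each class. Shift $n$ by $t$ and average over $1\le t\le Q_\theta$. Up to an error $O(2^sy^{-s})$, the expression becomes $\E_{n\in I}Z_{\sigma(n)}(n)$, where
\[
Z_\sigma=\E_\theta Z_{\sigma,\theta},\qquad Z_{\sigma,\theta}(n)=\E_{t\le Q_\theta}\,\nu_\theta(n+t)\Psi_\theta(n_\sigma+t),\qquad|Z_{\sigma,\theta}|\le2^s.
\]
Choose an integer $m\ge1$ with $N^{4\eta}\le y^{ms}\le N^{5\eta}$. Expand $\E_{n\in I}|Z_\sigma(n)|^{2m}$, using $2ms$ independent moduli. If one of them is coprime to $\Delta$ and to all the others, then by (ii) the corresponding term has mean zero over its period. That period is at most $N^{(10B+1)\eta}$, so the mean over $I$ is $O(2^{2ms}y^{-ms/2})$.

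Otherwise, form the graph on the $2ms$ moduli and $\Delta$ in which two vertices are joined if they share a factor. No modulus is isolated. Two-colouring a spanning forest gives a set of at least $ms$ moduli, each of which shares a factor with $\Delta$ or with a modulus outside the set. Conditioning on the moduli outside the set and using \eqref{eq:coprime}, we see that this has probability at most $2^{2ms}y^{-ms/2}$. Therefore
\[
\big|\E_{n\in I}Z_{\sigma(n)}(n)\big|^{2m}\le\sum_\sigma\E_{n\in I}|Z_\sigma(n)|^{2m}\ll N^\eta4^{2ms}y^{-ms/2}\le4^{2ms}y^{-ms/4}.\qedhere
\]
\end{proof}

We shall twice use the following consequence of the divisor bound. For fixed $r$,
\begin{equation}\label{eq:lcm}
\sum_{d_1,\dots,d_r\le N^{O(1)}}\frac1{\lcm(d_1,\dots,d_r)}\les1.
\end{equation}

\begin{prop}\label{prop:start}
In the setting of Theorem \ref{thm:dilations}, let $\gamma_0$ be sufficiently small and put $V=V[b^{*j}]$. If $\sum|VF|^2\ges N/D$, then $U_{k,D}(V^*V_gF)\ges1$ for $k=2\lceil C\rceil+2$ and some $g\les1$.
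\end{prop}

\begin{proof}
Let $e_1,\dots,e_j$ be independent with law $|b|$. Write $e_S=\prod_{i\in S}e_i$, $e=e_1\cdots e_j$ and $u_e=V^*V_eF$. Since $\sum V^*VF\cdot\overline F=D\sum|VF|^2$, there is $\delta\ges1$, tending to zero, such that
\[
\E\Big|\sum_nu_e(n)\overline{F(n)}\Big|\ge\delta N,\qquad|u_e|\le1/\delta,\qquad\operatorname{supp}u_e\subset[1,N/\delta].
\]
Put $L=\lceil\delta^{-2k-2}\rceil$. Shift $n$ by $h\in[1,L]$, and replace $F(n+\cdot)$ by the word $\mathbf w$ belonging to a representative of the $L$-type of $n$. By H\"older's inequality, one of these at most $L^C$ words satisfies
\[
\E\sum_n\big|\E_{h\le L}\,u_e(n+h)\overline{\mathbf w(h)}\big|^k\gg\delta^kL^{-C}N.
\]
Expand the power. The tuples $(h_1,\dots,h_k)$ in which every entry is repeated contribute $O(L^{-k/2}\delta^{-k-1}N)$, which is negligible. So there is a tuple in $[1,L]^k$, with one entry different from all the others, such that $|\E\sum_n\prod_i\cC^iu_e(n+h_i)|\ges N$.

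We now move the factors of $e$ from the dilation into the shifts. For $S\subset\{1,\dots,j\}$ put
\[
A_S=\frac{e_S}{ND}\sum_n\prod_{i=1}^k\cC^i(V^*V_{e_S}F)\Big(n+\frac e{e_S}h_i\Big).
\]
The number $\alpha_l=\E A_S$ depends only on $l=|S|$, and we have shown that $|\alpha_j|\ges1$. We claim that its forward differences satisfy
\begin{equation}\label{eq:differences}
|\nabla^s\alpha_l|\les y^{-s/8}\qquad(s\ge1,\ l+s\le j,\ y^{Bs}\le D).
\end{equation}
To prove this, put $\theta=(e_1,\dots,e_s)$, freeze the other $e_i$, and let $g=e_{s+1}\cdots e_{s+l}$. Then $\nabla^s\alpha_l$ is the expectation of the alternating sum of $A_{S\cup\{s+1,\dots,s+l\}}$ over $S\subset\{1,\dots,s\}$. Expand each $V^*$, with variables $\bd=(d_1,\dots,d_k)$, and take $e_Sn$ as the new variable of summation. The alternating sum becomes
\[
\sum_{\bd}\frac{\lambda(\bd)}{\Delta}\cdot\frac g{ND}\sum_n\nu_\theta(n)\Psi_\theta(n),
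\]
where $\lambda(\bd)$ is bounded, $\Delta=\lcm(d_1,\dots,d_k)$, and
\begin{align*}
\nu_\theta(n)&=\Delta\sum_{S\subset\{1,\dots,s\}}(-1)^{s-|S|}e_S\prod_i1_{e_Sd_i\mid n+eh_i},\\
\Psi_\theta(n)&=\prod_i\cC^iF\big(\lfloor g(n+eh_i)/d_i\rfloor\big).
\end{align*}
The divisibility conditions for $S$ define at most one class modulo $e_S\Delta$, which gives hypothesis (i) of Lemma \ref{lem:types}. If $e_i$ is coprime to $Q_\theta/e_i$, then adding $i$ to $S$ just adds the condition $e_i\mid n$, which gives (ii). For (iii), classify $n$ by its residue modulo $\Delta$ and by the $\lceil D^{k+4}\rceil$-types of the numbers $\lfloor gn/d_i\rfloor$. There are $D^{O_C(1)}\le N^\eta$ classes if $\gamma_0$ is small. All the $\Psi_\theta$ are supported in one interval of length $\approx ND/g\ges N$. The lemma and \eqref{eq:lcm} now give \eqref{eq:differences}, because $4^s\les1$.

Newton's formula with remainder gives
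\[
|\alpha_j|\le3^j\max_{l<s}|\alpha_l|+2^j\max_l|\nabla^s\alpha_l|.
\]
Since $y$ and $3^j$ are $N^{o(1)}$, we can choose $s$ with $y^s=N^{o(1)}$ so large that the last term is at most $|\alpha_j|/2$. Then $|\alpha_l|\ges1$ for some $l<s$. Fix a suitable value $g=e_1\cdots e_l\les1$. The function $u=V^*V_gF$ is at scale $ND$ and satisfies
\[
\Big|\sum_mp(m)\sum_n\prod_i\cC^iu(n+mh_i)\Big|\ges ND,
\]
where $p=|b|^{*(j-l)}$ is a weight of size $D$.

After relabelling, $h_1$ differs from the other $h_i$. Then $u$ correlates with a function $\Phi(n)=\sum_mp(m)\prod_{i\ge2}u_i(n+m(h_i-h_1))$, where each $u_i$ is $u$ or $\overline u$. We check that $\Phi$ is $(k,D)$-dual. Splitting the shifts $t_i$ into a bounded number of residue classes, we may assume that they are multiples of $\prod_{i\ge2}(h_i-h_1)$. In $\Phi(n+t_1+\dots+t_k)$, replace $m$ by $m-\sum_{i\ge2}t_i/(h_i-h_1)$. The factor $u_i$ then omits $t_i$, and the factor $p\les1/D$ omits $t_1$. Only $\les D$ values of $m$ occur. Lemma \ref{lem:gowers}(ii) completes the proof.
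\end{proof}

\subsection{Lengthening the windows}
The windows in Proposition \ref{prop:start} are too short for Theorem \ref{thm:windows}. We enlarge the scale and the window together.

\begin{prop}\label{prop:ascent}
For $k\ge2$ there is $K_1=K_1(k)\ge1$ with the following property. Let $a$ be any weight of size $D=N^{\gamma+o(1)}$, with $\gamma>0$ fixed. Suppose that $v$ is at scale $X/D$, that $D^{K_1}\le H\le XN^{-1/2}$, and that $U_{k,H}(V^*v)\ges1$. Then $U_{k,H'}(V^*v')\ges1$ for some $v'$ at scale $X$ and some $H'\approx HD$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:gowers}(iii), $V^*v$ correlates with a $(k,H)$-dual function $\Phi$ at scale $X$. By Cauchy--Schwarz, $\sum|V\Phi|^2\ges X/D$, that is, $\sum V^*V\Phi\cdot\overline\Phi\ges X$. So $V^*V_e\Phi$ correlates with $\Phi$ for $\ges D$ values of $e$ in the support of $a$. Choose $E\approx D$ and $H_1\approx HD$ with $H_1/H\le e\le E$ on this support. For $g\le E$ put
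\[
\mathcal A(g)=\frac g{XD}\sum_{n,h}\phi_{H_1/g}(h)\,\Delta_h(V^*V_g\Phi)(n)\ge0.
\]
Lemma \ref{lem:gowers}(ii) shows that $\E_{e\le E}\mathcal A(e)\ges1$.

Expand the $2^k$ copies of $V^*$, with variables $\bd=(d_\omega)$. Let $\Lambda_{\bd}$ be the lattice of $(n,h)\in\Z^{k+1}$ with $d_\omega\mid n+\omega\cdot h$ for every $\omega$. Its index $\iota_{\bd}$ lies between $\lcm(d_\omega)$ and $E^{2^k}$. On this lattice define
\[
\Psi_{\bd}(n,h)=H_1^k\phi_{H_1}(h)\prod_\omega\cC^{|\omega|}\Phi\Big(\frac{n+\omega\cdot h}{d_\omega}\Big).
\]
Since $\phi_{H_1/g}(h)=g^k\phi_{H_1}(gh)$, we have
\[
\mathcal A(g)=\sum_{\bd}\frac{\lambda(\bd)}{\iota_{\bd}}\cdot\frac{g^{k+1}}{S_{\bd}}\sum_{x\in\Lambda_{\bd}}\Psi_{\bd}(gx),\qquad S_{\bd}=\frac{XDH_1^k}{\iota_{\bd}},
\]
with bounded coefficients $\lambda(\bd)$ that do not depend on $g$.

Identify $\Lambda_{\bd}$ with $\Z^{k+1}$ by a basis whose entries are at most $\iota_{\bd}$. If $K_1$ is large, then $\Psi_{\bd}$ is $(k,\lceil E^{K_0}\rceil)$-dual, because each of its factors is. The relevant neighbourhood of its support has $\les S_{\bd}$ points. Lemma \ref{lem:restrict} and \eqref{eq:lcm} give $\mathcal A(g)\ges1$ for some $g\les1$. Take $v'=V_g\Phi$ and $H'=H_1/g$.
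\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dilations}]
If the conclusion fails, then the hypothesis of Proposition \ref{prop:start} holds along a subsequence. We obtain a function $u$ at scale $X=ND$ with $U_{k,H}(u)\ges1$, where $H=D$. Put $j'=\lfloor j/K_1\rfloor$, and from now on let $V$ and $V^*$ refer to the weight $a=b^{*j'}$. Since $b^{*j}=a*b^{*(j-j')}$, our function $u$ has the form $V^*v$.

Each application of Proposition \ref{prop:ascent} multiplies $X$ and $H$ by $\approx Y^{j'}$, which is a fixed power of $N$, and preserves $X/H\approx N$. After a fixed number of applications we may use Theorem \ref{thm:windows} with $A=2$. This gives
\[
\Big|\sum_{d\equiv r\ (\mathrm{mod}\ q)}b^{*j'}(d)d^{i\tau}\Big|\ges1,\qquad q\les1,\quad|\tau|\le N^{O(1)}.
\]
Write $b=b_0+b_1$, where $b_0$ is the restriction of $b$ to integers coprime to $q$. By \eqref{eq:coprime}, $\|b_1\|_1\le y^{-1/2}$. In each term of the binomial expansion, freeze the variables belonging to $b_1$. The congruence condition on the product of the other variables is a combination of at most $q$ characters, with coefficients of modulus at most $1$. So the left side is at most $q(y^{-1/B}+y^{-1/2})^{j'}$. Since $y^B\ge Y$, this is smaller than a fixed negative power of $N$, a contradiction.
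\end{proof}

\section{The general case}\label{sec:general}

A positive proportion of the integers up to $N$ have no divisor of the size required by Theorem \ref{thm:dilations}. We therefore need an estimate for a single block. Fix $0<\epsilon<1/4$, put $z=\exp((\log N)^\epsilon)$, and call an integer \emph{rough} if it has no prime factor $\le z$. In this section
\[
\|f\|^2=\sum_{n\ge1}\frac{|f(n)|^2}n.
\]
Let $\mathcal K(Q)$ be the absolutely convex hull of the functions $V_dF$ with $d\le Q$. As $\sum_{x<n\le2x}1/n\le1$ for every $x>0$, its elements have norm at most $1$.

\subsection{The case of a single block}

\begin{lem}\label{lem:isometry}
There is $\eta_1=\eta_1(C)>0$ such that, for large $N$ and all $f\in\mathcal K(N^{\eta_1})$,
\[
\sum_{\substack{e\le N^{\eta_1}\\ e\text{ rough}}}\frac1e\,\Big|\|V_ef\|^2-\|f\|^2\Big|\le z^{-1/10}.
\]
\end{lem}

\begin{proof}
Let $d,d'\le N^{2\eta_1}$ and $z\le P\le N^{\eta_1}$, and let $p$ be a uniformly random prime in $(P,2P]$. Apply Lemma \ref{lem:types} with $s=\Delta=1$, $y=P$, $B=2$ and $\Psi(n)=F(dn)\overline{F(d'n)}$. The classes are given by the $\lceil N^{5\eta_1}\rceil$-types of $dn$ and $d'n$. If $\eta_1$ is small, partial summation yields
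\[
\E_p\Big|\sum_n(p1_{p\mid n}-1)\frac{\Psi(n)}n\Big|\ll P^{-1/8}.
\]
By convexity and dyadic summation, every $f'\in\mathcal K(N^{2\eta_1})$ satisfies
\[
\sum_{z<p\le N^{\eta_1}}\frac1p\Big|\|V_pf'\|^2-\|f'\|^2\Big|\ll z^{-1/8}.
\]
Now pass from $f$ to $V_ef$ one prime at a time. Each step corresponds to a factorization $e=e'pe''$, with $f'=V_{e'}f$. The sums over $e'$ and $e''$ cost $O((\log N)^2)$.
\end{proof}

\begin{prop}\label{prop:contract}
Fix $0<\kappa<1$. Let $b$ be a block with $y\ge z$, and let $f\in\mathcal K(Q)$ with $Q\les1$. Then, for large $N$,
\[
\|V[b]f\|\le\kappa\|f\|+z^{-1/30}.
\]
\end{prop}

\begin{proof}
Put $\gamma=\min(\gamma_0,\eta_1/2)$, and choose $t$ with $Y^t=N^{\gamma+o(1)}$. Let $e_1,\dots,e_t$ be independent with law $|b|$. We regard $\xi=V_{e_1\cdots e_t}f$ as a vector in the Hilbert space of random sequences with squared norm $\E\|\cdot\|^2$.

Let $\Pi_i$ be the orthogonal projection which, in the variable $e_i$, projects onto the unit vector $\overline b/|b|$. These projections commute, and $\Pi_S=\prod_{i\in S}\Pi_i$ satisfies
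\[
\|\Pi_S\xi\|^2=\E\,\big\|V_{e_1\cdots e_{t-|S|}}V[b]^{|S|}f\big\|^2.
\]
We can remove the $e_i$ one at a time by Lemma \ref{lem:isometry}, at a cost of $(\log N)^Bz^{-1/10}$ each. Hence
\[
\|\xi\|^2=\|f\|^2+O(z^{-1/11}),\qquad\|\Pi_i\xi\|^2=\|V[b]f\|^2+O(z^{-1/11}).
\]

Put $j=\lceil\kappa^2t\rceil$. Checking on each joint eigenspace of the $\Pi_i$ gives the operator inequality
\begin{equation}\label{eq:operator}
\frac1t\sum_{i=1}^t\Pi_i\le\kappa^2+\sum_{|S|=j}\Pi_S.
\end{equation}
The law $p$ of $e=e_1\cdots e_{t-j}$ satisfies $\sum_{e\mid n}ep(e)\les1$ for $n\le2N$. Also $\|V_df'\|^2\le d\|f'\|^2$ for every $f'$. So for $|S|=j$, Theorem \ref{thm:dilations} gives
\[
\|\Pi_S\xi\|^2\les\|V[b]^jf\|^2\le Q\,\|V[b]^jF\|^2\les N^{-c}.
\]
There are at most $2^t\les1$ sets $S$. Testing \eqref{eq:operator} on $\xi$ yields $\|V[b]f\|^2\le\kappa^2\|f\|^2+O(z^{-1/11})$.
\end{proof}

\subsection{Decomposing the M\"obius function}
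Fix a large number $R$. The part of $\mu(d)/d$ built from primes in $(y,y^R]$ has $\ell^1$ norm about $R$. We show that all but $O(1)$ of this mass can be put into blocks.

\begin{lem}\label{lem:decomp}
There are an absolute constant $C_0$ and a constant $B=B(R,\epsilon)$ such that the following holds for large $N$. Let $z\le y\le\exp((\log N)^{1-\epsilon})$. Put $a(d)=\mu(d)/d$ if all prime factors of $d$ lie in $(y,y^R]$, and $a(d)=0$ otherwise. Then
\[
a=a^\sharp+\sum_\nu\lambda_\nu b_\nu,\qquad\|a^\sharp\|_1\le C_0,\qquad\sum_\nu|\lambda_\nu|\le C_0R,
\]
where the $b_\nu$ are blocks with first parameter $y$.
\end{lem}

\begin{proof}
Let $\sigma$ be the convolution exponential of the measure $-1_{[1,R]}(t)\,\mathrm dt/t$. It has the form $\delta_0+\varphi(t)\,\mathrm dt$. The function $\varphi$ is supported on $[1,\infty)$, integrable, and of bounded variation, because it is the convolution of $1_{[1,R]}(t)/t$ with a finite measure.

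We claim that $\sigma$ has total variation $O(1)$, uniformly in $R$. Its Laplace transform is $\exp(-J(s)+J(Rs))$, where $J(s)=\int_1^\infty\exp(-st)\,\mathrm dt/t$. Let $\varrho$ and $\omega$ be the Dickman and Buchstab functions, extended by zero. Their Laplace transforms are $\exp(-J(s))/s$ and $\exp(J(s))-1$. Both functions have bounded variation, and $\varrho$ is integrable \cite[Chapters III.5 and III.6]{Te}. With $\omega_R(t)=\omega(t/R)/R$, we thus have $\sigma=\mathrm d\varrho+\varrho*\mathrm d\omega_R$, which proves the claim.

Define $a'(1)=1$, and for primes $p>y$ put
\[
a'(p)=\varphi\Big(\frac{\log p}{\log y}\Big)\frac{\log p}{p\log y}.
\]
Let $a'$ vanish elsewhere. By the prime number theorem $\|a'\|_1=O(1)$. Suppose that $|\tau|$ and the modulus of $\chi$ are at most $2\exp((\log N)^2)$. Then the error in \eqref{eq:pnt} is $O(x^{10/11})$ for $x\ge y$. Use partial summation, together with the Euler product in the case of $a$. We find that $\widehat a(\chi,\tau)$ and $\widehat{a'}(\chi,\tau)$ are both equal to
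\[
\exp\Big(-1_{\chi\text{ principal}}\int_1^Ry^{i\tau t}\,\frac{\mathrm dt}t\Big)+O_R(y^{-1/11}).
\]

Take a smooth $\psi\ge0$, supported in $[-1,1]$, with $\sum_{\nu\in\Z}\psi(t-\nu)=1$. Put $\beta_\nu(d)=(a-a')(d)\psi(\log d-\nu)$. By Fourier inversion, $\widehat{\beta_\nu}(\chi,\tau)\ll_Ry^{-1/11}$ in the range required of a block. Rankin's trick gives
\begin{equation}\label{eq:rankin}
\sum_{d>y^t}|a(d)|\ll_R\exp(-t/R).
\end{equation}
So for $B$ large, $|a-a'|$ has mass at most $1$ beyond $y^{B-1}$. Retain those $\nu$ with $\exp(\nu+1)\le y^B$ and $\lambda_\nu:=\|\beta_\nu\|_1\ge1/\log N$. For these $\nu$, the function $b_\nu=\beta_\nu/\lambda_\nu$ is a block, provided that $B\ge\max(12,1/\epsilon)$. The other $\beta_\nu$ have total mass at most $2$, and we add them to $a'$ to form $a^\sharp$. Finally, $\sum\lambda_\nu\le\|a\|_1+\|a'\|_1\ll R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complexity}]
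Multiplying by the indicator of an interval raises the complexity exponent by at most an absolute constant. By dyadic decomposition and partial summation, it therefore suffices to show that
\[
\Sigma=\sum_n\frac{\mu(n)F(n)}n\ll(\log N)^{-1+4\epsilon}
\]
for $F$ supported in $(N,2N]$.

Put $y_i=z^{R^i}$, and let $m$ be maximal with $y_m\le\exp((\log N)^{1-\epsilon})$. Then $R^m\asymp_R(\log N)^{1-2\epsilon}$. Let $a_i$ be the function of Lemma \ref{lem:decomp} for $y=y_i$. Let $\mathcal R$ be the set of positive integers with no prime factor in $(z,y_m]$. By multiplicativity,
\[
\Sigma=\sum_{r\in\mathcal R}\frac{\mu(r)}r\,\big(V[a_0]\cdots V[a_{m-1}]F\big)(r).
\]
By \eqref{eq:rankin}, we may truncate each $a_i$ at $D_*=\exp((\log N)^{1-\epsilon/2})$, with an error smaller than any power of $1/\log N$. The truncation affects only the part $a_i^\sharp$. Each $V[a_i]$ is now a combination of single dilations, with coefficients of total mass at most $C_0$, and of block operators, with coefficients of total mass at most $C_0R$.

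Expand the product, and consider a term containing $l$ blocks. Without its coefficient, it is a function $f\in\mathcal K(D_*^m)$, supported in an interval $I$ at height $\approx N$ whose endpoints have ratio $2\cdot8^m$. Note that $D_*^m\les1$. Apply the single dilations first, and then use Proposition \ref{prop:contract} $l$ times with $\kappa=1/R$. This gives
\[
\|f\|\le R^{-l}+mz^{-1/30}.
\]

The fundamental lemma of the sieve \cite[Chapter 6]{IK} provides a majorant $\nu(r)=\sum_{e\mid r}\lambda^+_e\ge1_{\mathcal R}(r)$. Here $|\lambda^+_e|\le1$, the sum is over rough $e\le y_m^{O(1)}$, and $\sum\lambda^+_e/e\ll R^{-m}$. Hence $\sum_{r\in I}\nu(r)/r\ll mR^{-m}$. By Lemma \ref{lem:isometry},
\[
\sum_r\frac{\nu(r)|f(r)|^2}r=\sum_e\frac{\lambda^+_e}e\|V_ef\|^2\ll R^{-m}\|f\|^2+z^{-1/10}.
\]
Cauchy--Schwarz now gives
\[
\sum_{r\in\mathcal R}\frac{|f(r)|}r\ll\sqrt m\,R^{-m-l}+z^{-1/40}.
\]
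Summing over all terms with their coefficients, we obtain
\[
\Sigma\ll\sqrt m\,(2C_0)^mR^{-m}+(2C_0R)^mz^{-1/40}+(\log N)^{-2}.
\]
Choose $R$ with $2C_0\le R^\epsilon$. The right side is then $O((\log N)^{-1+4\epsilon})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion is the case $H=N$ of the second. We may assume that $|f|\le1$. In the left-invariant framing, the derivative of $T$ is the constant matrix $\mathrm{Ad}(g^{-1})\circ\mathrm d\alpha$. So for every $h\in\Z$, the map $T^h$ has Lipschitz constant $O((1+|h|)^{\dim G})$.

Given $L\ge2$, partition the support of $f$ into $O(L^{A\dim G})$ cells of diameter at most $L^{-A}$. Label a point $x$ by the first $h_0\in[-L,L]$ with $T^{h_0}x\in\operatorname{supp}f$, together with the cell containing $T^{h_0}x$. Use one further label if there is no such $h_0$. If $A$ is large in terms of $T$ and $f$, then two points with the same label satisfy $|f(T^hx)-f(T^hx')|\le1/L$ for $|h|\le L$. There are $L^{O(1)}$ labels.

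Now take any points $x_k$ and any $\zeta_k\in\{\pm1,\pm i\}$. Put $F(n)=\zeta_kf(T^nx_k)$ for $kH<n\le(k+1)H$ and $0\le k<N/H$, and put $F(n)=0$ otherwise. If $L\le H$, then $[n-L,n+L]$ meets at most three of these intervals. We may then define the $L$-type of $n$ by the relative positions of their endpoints inside $[n-L,n+L]$, the corresponding $\zeta_k$, and the labels of the corresponding points $T^nx_k$. If $L>H$, there are only $O(N+L)\le L^{O(1/\theta)}$ different words $(F(n+h))_{|h|\le L}$. Thus $F$ has a complexity exponent depending only on $T$, $f$ and $\theta$. Theorem \ref{thm:complexity}, with suitable choices of the $x_k$ and $\zeta_k$, gives the result.
\end{proof}

\end{document}
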